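\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\renewcommand*{\div}{\operatorname{div}}
\newcommand*{\sgn}{\operatorname{sgn}}
\newcommand*{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\F}{\mathbf{F}}
\newcommand*{\Kato}{\mathrm{Kato}}
\newcommand*{\new}{\mathrm{new}}
\newcommand*{\cA}{\mathcal{A}}
\newcommand*{\cG}{\mathcal{G}}
\newcommand*{\cL}{\mathcal{L}}
\newcommand*{\cM}{\mathcal{M}}
\newcommand*{\cP}{\mathcal{P}}
\newcommand*{\cR}{\mathcal{R}}

\begin{document}

\title[Blow-up of axisymmetric viscous plasmas]{Axisymmetric Viscous Plasmas Without Swirl: Finite-Time Blow-Up at Every Speed of Light}
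\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth solutions of the three-dimensional incompressible Navier--Stokes--Maxwell equations can blow up in finite time in the class of axisymmetric flows without swirl carrying an azimuthal magnetic field. In this class the Navier--Stokes and viscous MHD equations are globally regular. Ars\'enio, Hassainia and Houamed proved the same for the Navier--Stokes--Maxwell system when the speed of light is large compared to the data. Our result shows that their restriction cannot be removed.

Blow-up occurs for all values of the viscosity, the conductivity and the speed of light, without external forces. The data are Schwartz functions. They may describe a fluid at rest with arbitrarily small electromagnetic energy, and they are dense among all finite-energy data with this symmetry.

The proof rests on a failure of the maximum principle for the Stokes system: an axisymmetric drag acting in a single direction can multiply the speed of a uniform stream by an arbitrarily large factor. We produce such drags with focusing electromagnetic pulses and use the resulting flow to amplify the next generation of pulses.
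\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

We study the Navier--Stokes--Maxwell system with solenoidal Ohm's law,
\begin{equation}\label{NSM}
\begin{cases}
\begin{aligned}
&\partial_tu+u\cdot\nabla u=\nu\Delta u-\nabla p+j\times B, &\quad \div u&=0,\\
&\tfrac1c\partial_tE-\nabla\times B=-j, & \div E&=0,\\
&\tfrac1c\partial_tB+\nabla\times E=0, & \div B&=0,\\
&j=\sigma\big(cE+P(u\times B)\big),
\end{aligned}
\end{cases}
\end{equation}
on $\R^3$. The unknowns are the velocity $u$ of a conducting fluid and the electromagnetic field $(E,B)$, and $P$ is Leray's projector. The viscosity $\nu$, the conductivity $\sigma$ and the speed of light $c$ are positive constants. The system is derived from kinetic theory in \cite{ASR}. Its smooth solutions satisfy
\begin{equation*}
\frac12\frac{d}{dt}\norm{(u,E,B)}_{L^2}^2+\nu\norm{\nabla u}_{L^2}^2+\frac1\sigma\norm{j}_{L^2}^2=0,
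\end{equation*}
and its formal limit as $c\to\infty$ is the viscous resistive MHD system.

Much of the Cauchy theory was developed for the variant of \eqref{NSM} in which Ohm's law is not projected. In two dimensions, Masmoudi \cite{Mas} proved global regularity for large data. In three dimensions, global solutions were constructed for small data in \cite{IK,GIM} and for small electromagnetic fields in \cite{AG}. See \cite{HIS} for recent results on large-time behavior.

Without symmetry, the regularity problem for \eqref{NSM} contains the one for the Navier--Stokes equations, where singularities have recently been announced (see \cite{NS} for an account). To isolate the effect of Maxwell's equations, one has to work in a class where the fluid equations are known to be regular.

\subsection{The axisymmetric structure}

Write $x=(x_h,z)$ and $r=|x_h|$, and let $(e_r,e_\theta,e_3)$ be the cylindrical frame. We call a real, divergence-free triple $(u,E,B)$ \emph{admissible} if
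\begin{equation*}
u=u_r(r,z)e_r+u_3(r,z)e_3,\qquad E=E_r(r,z)e_r+E_3(r,z)e_3,\qquad B=B_\theta(r,z)e_\theta .
\end{equation*}
Thus $u$ and $E$ have no swirl and $B$ has pure swirl. This structure is preserved by \eqref{NSM}.

In this class the Navier--Stokes and Euler equations are globally regular \cite{UY}. So is the viscous MHD system, with resistivity \cite[Corollary 1.2]{AHH} or without it \cite{Lei}. A singularity with this symmetry was recently constructed for ideal MHD \cite{IMHD}, which has no dissipation at all.

For the full system \eqref{NSM}, Ars\'enio, Hassainia and Houamed \cite[Theorem 1.1]{AHH} proved the following. Consider admissible data $(u_0^c,E_0^c,B_0^c)_{c>0}$, with initial currents $j_0^c$, such that
\begin{equation}\label{AHH:hyp}
\sup_{c>0}\Big(\norm{u_0^c}_{H^1}+\norm{r^{-1}\nabla\times u_0^c}_{L^2}+\norm{(E_0^c,B_0^c)}_{H^{3/2}}+c^{-1}\norm{(E_0^c,B_0^c)}_{\dot B^{5/2}_{2,1}}+\norm{j_0^c}_{H^{1/2}}\Big)<\infty .
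\end{equation}
Then there is $c_0$, depending on this bound, such that for $c>c_0$ the system has a unique global solution. It satisfies, in particular,
\begin{equation}\label{AHH:class}
\nabla u\in L^2(\R^+;H^1),\qquad (u,E,B)\in L^\infty(\R^+;H^1\times H^{3/2}\times H^{3/2}).
\end{equation}

\subsection{Aims and main results}

The theorem of \cite{AHH} leaves open whether the condition $c>c_0$ is needed, that is, whether \eqref{NSM} is globally regular in the admissible class, as its fluid limits are. We show that it is not.

\begin{thm}[Finite-time blow-up]\label{thm:main}
Let $\nu,\sigma,c>0$ and $0\le s<\frac14$, and let $(\bar u_0,\bar E_0,\bar B_0)\in H^s(\R^3)$ be admissible. For every $\epsilon>0$ there are admissible Schwartz data with
\begin{equation*}
\norm{(u_0,E_0,B_0)-(\bar u_0,\bar E_0,\bar B_0)}_{H^s}\le\epsilon
\end{equation*}
and a time $T_*\in(0,\epsilon]$ with the following property. The solution of \eqref{NSM} with these data is admissible, belongs to $C^\infty([0,T_*);H^n)$ for every $n$, and satisfies
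\begin{equation}\label{blowup}
\limsup_{t\uparrow T_*}\int_0^tu_3(t',ct'e_3)\,dt'=\infty .
\end{equation}
In particular $u\notin L^1(0,T_*;L^\infty)$. If $\bar u_0=0$, one can take $u_0=0$.
\end{thm}

The proof is completed in Section \ref{sec:closing}.

\begin{cor}[Necessity of the threshold]\label{cor:threshold}
For all $\nu,\sigma,c_1>0$ there is a family of admissible Schwartz data satisfying \eqref{AHH:hyp}, with zero velocity and arbitrarily small energy, for which \eqref{NSM} has no solution in the class \eqref{AHH:class} when $c=c_1$.
\end{cor}

\begin{proof}
Let $(0,E_0,B_0)$ be given by Theorem \ref{thm:main} for $c=c_1$ and $(\bar u_0,\bar E_0,\bar B_0)=0$. The family equal to $(0,c_1E_0/c,B_0)$ for $c\ge c_1$, and to zero for $c<c_1$, satisfies \eqref{AHH:hyp}. A solution in the class \eqref{AHH:class} has $u\in L^2L^\infty$ and $(E,B)\in L^\infty L^3$. By the weak--strong uniqueness estimate of \cite[Proposition 5.1]{AHH}, which is local in time, it coincides with ours on $[0,T_*)$. This contradicts \eqref{blowup}.
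\end{proof}

\begin{rem}
Nothing in \eqref{NSM} prevents the fluid from moving faster than light, and our solutions do so. Theorem \ref{thm:main} shows that this regime can be reached from rest with arbitrarily little energy. We make no claim about the stability of the singularity, or about the unprojected Ohm's law, for which the drag described below is different.
\end{rem}

\subsection{Challenges and ingredients of proof}

Take $c=\sigma=1$ and consider a wave $B=\sqrt2\operatorname{Re}(be^{i\lambda(z-t)})$, $E\approx B\times e_3$, where $\lambda$ is large and $b$ has pure swirl. Ohm's law gives $j\approx(u_3-1)e_3\times B$. This has two consequences. The amplitude $b$ grows at the rate $\frac12(u_3-1)$, and the mean Lorentz force is the vertical drag $-|b|^2(u_3-1)e_3$. The first effect is a form of superradiance \cite{BS}. It was used by Yu \cite{Yu} to prove instability of the Maxwell--Ohm equations with a \emph{prescribed} velocity.

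We add infinitely many generations of waves to the initial data. Each generation is amplified by the flow that the preceding one creates. Cascades of this type were introduced for forced fluid equations by C\'ordoba and Mart\'inez-Zoroa (see \cite{CMZ}). Seeding every layer at time zero, on top of an exact parent solution, is also the scheme of the recent constructions of Euler singularities \cite{Zhe,ABC}. In the present problem there are three obstacles.

\emph{The force is a drag.} It pulls $u_3$ toward $1$, whereas a cascade needs $u_3-1$ to increase. A weak drag always slows the stream down, because the relevant component of the Stokes kernel is positive. In Section \ref{sec:stokes} we show that a strong axisymmetric drag can speed it up. A slowly sloping membrane builds up an arbitrarily large suction in a thin horizontal film, and the suction drives a jet through a hole on the axis. By nesting $N$ such configurations we gain a factor exponential in $N$.

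\emph{The waves that create the drag are themselves amplified.} They must keep their shape while they provide a large gain to the next generation. We therefore use a long train of pulses. Each pulse focuses into the required shape for a short time, contributes a small gain, and then diffracts. The next generation has a much higher frequency, stays near the axis, and collects the gain of the whole train. This is done in Section \ref{sec:pulses}.

\emph{Errors are amplified too.} We design the drag so that $u_3$ nearly attains its maximum at the point where the next generation sits. In Section \ref{sec:asymptotics} we deduce that no perturbation grows substantially faster than that generation. A leading-order approximate solution is then enough.

\subsection{Notation}

We write $\norm{\cdot}_p$ for the norm of $L^p(\R^3)$, $D=-i\nabla$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $\Delta_h$ for the horizontal Laplacian. The letter $\chi$ denotes a smooth radial cutoff with values in $[0,1]$, equal to $1$ on the unit ball and supported in the open ball of radius $2$. We set
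\begin{equation*}
\norm{m}_{\Kato}=\sup_x\int\frac{|m(y)|}{|x-y|}\,dy,
\end{equation*}
and we let $\norm{b}_{\cM}$ be the norm of multiplication by $|b|$ from $\dot H^1$ to $L^2$, or equivalently from $L^2$ to $\dot H^{-1}$. Hardy's inequality and the embeddings $\dot H^1\subset L^6$ and $\dot H^1\subset L^\infty_z\dot H^{1/2}_h\subset L^\infty_zL^4_h$ give
\begin{equation}\label{embeddings}
\norm{|b|^2}_{\Kato}\lesssim\norm{b}_{\dot H^{1/2}}^2,\qquad
\norm{b}_{\cM}\lesssim\norm{b}_3,\qquad
\norm{b}_{\cM}\lesssim\big\Vert|D_h|^{1/2}b\big\Vert_2 .
\end{equation}
Symbols introduced inside the proofs of Section \ref{sec:stokes} are local to that section.

\section{Stokes flows with a vertical drag}\label{sec:stokes}

For a scalar function $F$, the decaying solution of $-\Delta v+\nabla p=Fe_3$, $\div v=0$, is
\begin{equation*}
\cG F=\frac1{8\pi}\Big(\frac{e_3}{|x|}+\frac{zx}{|x|^3}\Big)*F .
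\end{equation*}
Let $GF$ be its third component. The kernel of $G$ lies between $(8\pi|x|)^{-1}$ and $(4\pi|x|)^{-1}$, and its symbol is $|\xi_h|^2|\xi|^{-4}$.

Let $0\le m\in L^1\cap L^\infty$ and $G_mf=G(mf)$. The operator $\sqrt m\,G\sqrt m$ is bounded and nonnegative on $L^2$. Hence, for $h$ bounded and continuous, the equation $(1+G_m)f=h$ has a unique bounded continuous solution, and
\begin{equation}\label{coercive}
\norm{\sqrt m f}_2\le\norm{\sqrt m h}_2 .
\end{equation}
We set $f_m=(1+G_m)^{-1}1$. This is the vertical velocity of the Stokes flow that tends to $e_3$ at infinity and is subject to the drag $-mv_3e_3$. Since $\norm{G_m}_{L^\infty\to L^\infty}\le\norm{m}_{\Kato}$, the map $m\mapsto f_m\in L^\infty$ is locally Lipschitz for the Kato norm.

\begin{prop}[Amplification by drag]\label{prop:amp}
Let $\varsigma=\pm1$, $b_0\ge1$ and $\eta\in(0,1)$. There is an axisymmetric field $\beta$ with pure swirl and $\hat\beta\in C_c^\infty$ such that $f=\varsigma f_{|\beta|^2}$ satisfies
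\begin{equation*}
f(0)\ge b_0,\qquad \sup f\le f(0)+\eta .
\end{equation*}
\end{prop}

\subsection{Flows with a small defect}

We first choose a flow $v$ and a force $F$, and only afterwards look for $m$. Let $\norm{\cdot}_*$ be the norm dual to $\norm{\nabla\varphi}_2$ on divergence-free axisymmetric fields $\varphi$ without swirl. A scalar $F$ acts on such fields by $\int F\varphi_3$, so that $\norm F_*=\norm{\nabla\cG F}_2$ if $F$ is axisymmetric. We write $Lv$ for the functional $\int\nabla v:\nabla\varphi$. The \emph{defect} of the pair $(v,F)$ is
\begin{equation*}
\mathfrak d(v,F)=\norm{Lv-F}_*^2+\int(Fv_3)_+\,dx .
\end{equation*}

A stream function $\psi$ defines the field $v=r^{-1}(\partial_r\psi\,e_3-\partial_z\psi\,e_r)$. If $\psi=r\partial_r\Phi$, then $v=e_3\Delta\Phi-\nabla\partial_z\Phi$ and $Lv=-\Delta^2\Phi$. Let $V$ be the field obtained from $\Phi=\frac z2\log(1+|x|^2)$. Its stream function $\Psi$ and its force $F_V=LV$ satisfy
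\begin{equation}\label{jet}
\Psi=\frac{zr^2}{1+|x|^2},\qquad V_3=\frac{2z(1+z^2)}{(1+|x|^2)^2},\qquad |\nabla V|\lesssim\langle x\rangle^{-2},\qquad |F_V|\le \frac{C_1|z|}{(1+|x|^2)^2}.
\end{equation}
In particular $|V_3|\le1$ and $V_3(\pm e_3)=\pm1$.

\begin{lem}\label{lem:defect}
Fix $b$ large enough. For small $\delta>0$ set $\epsilon=\delta|\log\delta|^{-2}$. There are an axisymmetric $F\in C_c^\infty$ and a Lipschitz, divergence-free, axisymmetric field $v$ without swirl, with $v-e_3\in\dot H^1$, such that as $\delta\to0$:
\begin{enumerate}
\item $\mathfrak d(v,F)=o(\epsilon)$ and $\sup|v_3|\le b+o(1)$;
\item on the balls $|x\pm e_3|\le\frac12$, the field $v(\epsilon x)$ converges uniformly to $-bV(x)$, and $\epsilon^2F(\epsilon x)$ stays bounded.
\end{enumerate}
\end{lem}

\begin{proof}
We use the variable $s=-\log r$. Suppose that $\Pi(s,z)$ vanishes for $s\le0$ and for large $|z|$, and does not depend on $s$ when $s$ is large. If $v$ and $\varphi$ have stream functions $\psi$ and $\psi_\varphi$, then
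\begin{equation}\label{thin}
\langle\partial_z^2\Pi,\varphi_3\rangle=2\pi\iint\partial_s\Pi\,\partial_z^2\psi_\varphi\,ds\,dz,\qquad
\int\partial_zv_r\,\partial_z\varphi_r\,dx=2\pi\iint\partial_z^2\psi\,\partial_z^2\psi_\varphi\,ds\,dz .
\end{equation}
The first identity is an integration by parts, in which $\psi_\varphi=0$ on the axis. In particular $\norm{\partial_z^2\Pi}_*\lesssim\norm{\partial_s\Pi}_{L^2(ds\,dz)}$. We construct $v$ as a sum $v^0+v^1+v^2$.

\emph{Step 1: the ambient flow.}
Let $\varrho=|x|$ and let $P_2$ be the second Legendre polynomial evaluated at $z/\varrho$. In the unit ball set
\begin{equation*}
\Phi=\kappa_0z^2\Big(\frac{\varrho^2}4-\frac7{12}\Big)=\kappa_0\phi(\varrho)\Big(\frac13+\frac23P_2\Big),\qquad \phi=\frac{\varrho^4}4-\frac{7\varrho^2}{12}.
\end{equation*}
The function $(\varrho\partial_\varrho+1)(\varrho\partial_\varrho+3)\phi$ vanishes at $\varrho=1$. Therefore $\Phi$ has a $C^2$ extension which, for $\varrho>1$, is a biharmonic function of the form
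\begin{equation*}
\tfrac14\varrho^2+c_1\varrho+c_2+c_3\varrho^{-1}+(c_4\varrho^{-1}+c_5\varrho^{-3})P_2 .
\end{equation*}
For $\kappa_0=0$ the extension is $(\varrho-1)^3/(4\varrho)$, and $\partial_\varrho^3\Phi$ jumps by $\frac32$ across the sphere. Fix $\kappa_0>0$ so small that the jump remains positive. The resulting field $v^0$ is bounded and Lipschitz, $v^0-e_3\in\dot H^1$, and
\begin{equation*}
v^0_3=\kappa_0z^2\quad\text{for }|x|\le1 .
\end{equation*}
The force $F^0=Lv^0$ is the sum of the constant $-10\kappa_0$ on the ball and a negative measure on the sphere. We assume $b\ge\sup|v^0|$.

\emph{Step 2: the membrane.}
Let $s_1\ge3$. Choose a smooth, concave, nondecreasing function $y$ on $[1,\infty)$ with $y(s)=s$ for $s\le s_1$ and $y$ constant for $s\ge s_1+1$. Let $\zeta\ge0$ be smooth, equal to $0$ for $s\le2$ and to $1$ for $s\ge3$. Set
\begin{equation*}
h=y^{-5/12},\qquad \mu=\kappa_1\zeta y^{1/12},\qquad n=\mu/h=\kappa_1\zeta y^{1/2},
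\end{equation*}
with $\mu=n=0$ for $s\le2$. For $s\ge3$,
\begin{equation*}
3\mu''-hn''=\mu\Big(-\frac{y''}{4y}+\frac{(y')^2}{48y^2}\Big)\ge0 .
\end{equation*}
Hence we can fix $\kappa_1>0$, independently of $s_1$, so that
\begin{equation}\label{membrane}
3\mu''-hn''\ge-6\kappa_0e^{-2s}\quad\text{for all }s\ge1 .
\end{equation}
Let $\mu_\infty$ and $h_\infty$ be the final values of $\mu$ and $h$. Since $\mu_\infty\ge\kappa_1s_1^{1/12}$, we can then fix $s_1$ so that
\begin{equation}\label{suction}
\mu_\infty\ge\pi C_1b .
\end{equation}
From now on, constants may depend on $s_1$ and $b$.

Let $\Pi^1=-\mu+nz/\delta$ for $0<z<\delta h(s)$, and $\Pi^1=0$ elsewhere. Define
\begin{equation*}
F^1=\partial_z^2\Pi^1,\qquad \psi^1=\chi(z/\sqrt\delta)\int_0^z(z-z')\,\partial_s\Pi^1(s,z')\,dz' .
\end{equation*}
The force $F^1$ consists of a negative measure on the membrane $z=\delta h$, a measure on the plane $z=0$, and a dipole layer of strength $-\mu$ on that plane. The function $\psi^1$ belongs to $W^{2,\infty}$ and is supported in $\{2\le s\le s_1+1,\ 0\le z\le2\sqrt\delta\}$. On this set, $\partial_z^2\psi^1-\partial_s\Pi^1$ and all components of $\nabla v^1$ other than $\partial_zv^1_r$ are $O(\sqrt\delta)$. By \eqref{thin},
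\begin{equation*}
\norm{Lv^1-F^1}_*^2\lesssim\delta^{3/2}=o(\epsilon).
\end{equation*}
We also have $|v_3^1|\lesssim\delta^{3/2}$ everywhere, and $v_3^1=e^{2s}\big(\frac12\mu''z^2-\frac1{6\delta}n''z^3\big)$ for $0\le z\le\delta h$. On the membrane, \eqref{membrane} therefore gives
\begin{equation}\label{membrane:sign}
v^0_3+v_3^1=\delta^2h^2\Big(\kappa_0+\frac{e^{2s}}6(3\mu''-hn'')\Big)\ge0 .
\end{equation}

\emph{Step 3: the jet.}
Let $\delta'=\delta h_\infty/4$. Let $\theta(s)=1-\chi(4s/|\log\delta|)$ for $s\ge0$ and $\theta(s)=0$ for $s<0$. Thus $\theta=0$ for $r\ge\delta^{1/4}$ and $\theta=1$ for $r\le\delta^{1/2}$. Define
\begin{align*}
\psi^2&=-b\epsilon^2\Psi(x/\epsilon)\,\chi(z/\delta')\,\chi(4r),\\
\Pi^2&=-\mu_\infty\theta(s)\,\chi\Big(\frac z{2\delta'}\Big)\Big(\frac1\pi\arctan\frac z\epsilon-\frac12\sgn z\Big),\\
F^2&=\partial_z^2\Pi^2-b\epsilon^{-2}F_V(x/\epsilon)\mathbf 1_{|x|<\delta'} .
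\end{align*}
By \eqref{jet}, the cutoffs in $\psi^2$ change $-bV(x/\epsilon)$ by $O(\epsilon^2|\log\delta|/\delta)$ in squared $\dot H^1$ norm. The cutoff of $F_V$ costs $O(\epsilon^2/\delta)$ in squared $L^{6/5}$ norm. Finally, $\norm{\partial_s\Pi^2}^2_{L^2(ds\,dz)}\lesssim\epsilon/|\log\delta|$. Hence
\begin{equation*}
\norm{Lv^2-F^2}_*^2\lesssim\epsilon/|\log\delta|=o(\epsilon).
\end{equation*}
The force $F^2$ is the sum of a dipole layer of strength $\mu_\infty\theta$ on $z=0$ and a function $\tilde F^2$. This function is supported in $\{r\le\delta^{1/4},\ |z|\le4\delta'\}$ and is bounded by $C\epsilon|z|(\epsilon^2+z^2)^{-2}$. For $0<|z|\le2\delta'$ we have
\begin{equation*}
\partial_z^2\Pi^2=\frac{2\mu_\infty\theta}{\pi}\,\frac{\epsilon z}{(\epsilon^2+z^2)^2},
\end{equation*}
so $\tilde F^2$ has the sign of $z$ there, by \eqref{jet} and \eqref{suction}. For $r\le\frac14$, the component $v_3^2$ has the sign of $-z$. Hence $\tilde F^2v_3^2\le0$ everywhere. Note also that $|v^2_3|\le b+o(1)$ and $|v_3^2|\lesssim\epsilon/|x|$.

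\emph{Step 4: the sign condition.}
Let $v=v^0+v^1+v^2$, and let $F$ be a radial mollification of $F^0+F^1+F^2$. With $\delta$ fixed, we let the mollification scale tend to zero. The mollified forces converge in $\norm\cdot_*$. We bound the upper limit of $\int(Fv_3)_+$ by considering each part of the force in turn.
\begin{itemize}
\item The measures on the sphere and on the membrane contribute nothing. They are negative, and $v_3\ge0$ on their supports by Step 1 and \eqref{membrane:sign}. The measure on $z=0$ contributes nothing because $v_3=0$ there.
\item The constant force in the ball contributes at most $C\int(|v_3^1|+|v_3^2|)\lesssim\delta^2+\epsilon\delta$.
\item On the support of $\tilde F^2$ we have $v^1=0$. Thus $\tilde F^2$ contributes at most $\int|\tilde F^2|\kappa_0z^2\lesssim\delta^{1/2}\epsilon\log(\delta/\epsilon)$.
\item The two dipole layers cancel for $r\le\sqrt\delta$. Near the remaining annulus $\sqrt\delta\le r\le e^{-2}$ we have $|v_3|\lesssim z^2+\epsilon^3r^{-4}|z|$. The contribution is $O(\epsilon^3/\delta)$.
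\end{itemize}
All these terms are $o(\epsilon)$, so $\mathfrak d(v,F)=o(\epsilon)$ if the mollification scale is small enough. The other assertions follow from the pointwise bounds above and from $v^0(0)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:amp}}

Take $b\ge b_0+1$ in Lemma \ref{lem:defect}. Multiply $(v,F)$ by $\varsigma$, and dilate so that $\epsilon$ becomes $1$. Then $\mathfrak d(v,F)\to0$ as $\delta\to0$. Let $\mathcal N$ be the ball of radius $\frac12$ around $x_*=-\varsigma e_3$. On $\mathcal N$, the function $v_3$ converges uniformly to a limit that is bounded below by a positive constant, is at most $b$, and equals $b$ at $x_*$.

Let $m_0=|F|/(|v_3|+\iota)$. If $\iota>0$ is small enough, depending on $\delta$, then
\begin{equation*}
\int_{\{F\ne0\}}\frac{(F+m_0v_3)^2}{m_0}\le8\int(Fv_3)_++2\iota\norm F_1=o(1).
\end{equation*}
Moreover $m_0$ is bounded on $\mathcal N$, uniformly in $\delta$.

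To control the maximum of the velocity we add a second drag, which acts only where the velocity exceeds $b'=b+\eta/4$. For $k\ge1$, let $\tilde v$ minimize the strictly convex functional
\begin{equation*}
\int|\nabla\tilde v|^2+m_0\tilde v_3^2+k(\tilde v_3-b')_+^2
\end{equation*}
among divergence-free fields in $\varsigma e_3+\dot H^1$. The minimizer is axisymmetric without swirl. With $\varpi=k(\tilde v_3-b')_+$, it satisfies
\begin{equation*}
\tilde v=\varsigma e_3-\cG(m_0\tilde v_3+\varpi),
\end{equation*}
and it is bounded and continuous. Testing with $e=\tilde v-v$ gives
\begin{equation*}
\int|\nabla e|^2+m_0(\tilde v_3-v_3)^2+\varpi(\tilde v_3-v_3)=-\int(F+m_0v_3)(\tilde v_3-v_3)-\langle Lv-F,e\rangle .
\end{equation*}
On the support of $\varpi$ we have $\tilde v_3-v_3\ge\eta/8$. Therefore
\begin{equation}\label{close}
\norm{\nabla(\tilde v-v)}_2+\norm\varpi_1\to0\quad\text{as }\delta\to0,\text{ uniformly in }k .
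\end{equation}

\emph{The value at $x_*$.}
In $\mathcal N$, the field $\tilde v+\cG(\varpi\mathbf 1_{\mathcal N})$ solves the Stokes system with a force bounded in $L^6$. By \eqref{close}, it has the same limit as $v$ in $L^2(\mathcal N)$. By interior regularity the convergence is uniform on the concentric ball $\mathcal N'$ of radius $\frac14$. Since $G(\varpi\mathbf 1_{\mathcal N})\ge0$, we get $\tilde v_3\le b+o(1)<b'$ on $\mathcal N'$. Thus $\varpi=0$ on $\mathcal N'$, and $G(\varpi\mathbf 1_{\mathcal N})(x_*)\to0$. It follows that $\tilde v_3(x_*)\to b$, uniformly in $k$. Fix $\delta$ so that $\tilde v_3(x_*)\ge b-\eta/4$ for all $k$.

\emph{The maximum.}
We use the principle of descent from potential theory \cite{Lan}. Write $\tilde v_3=H_k-G\varpi_k$, where $H_k=\varsigma-G(m_0\tilde v_3)$. The functions $H_k$ are bounded, equicontinuous, and tend to $\varsigma$ at infinity, uniformly in $k$. Hence the supports of the $\varpi_k$ stay in a fixed ball.

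Suppose that $\tilde v_3(x_k)\ge b'+\eta/4$ along a sequence $k\to\infty$. After extraction, $x_k\to x$, $H_k\to H$ uniformly, and $\varpi_k$ converges weakly to a measure $\varpi_\infty$. By lower semicontinuity,
\begin{equation*}
H(x)-G\varpi_\infty(x)\ge b'+\eta/4 .
\end{equation*}
In particular $G\varpi_\infty(x)$ is finite. The averages of the kernel over balls are bounded by a multiple of its value at the center. So, by dominated convergence, $G\varpi_\infty(x)$ is the limit of the averages of $G\varpi_\infty$ over small balls around $x$. On the other hand $\int(\tilde v_3-b')_+\le C/k$, so that $H-G\varpi_\infty\le b'$ almost everywhere. This is a contradiction. We fix $k$ with $\sup\tilde v_3\le b+\eta/2$.

The function $m=m_0+\varpi/\tilde v_3$ is nonnegative, bounded, axisymmetric and compactly supported, and $\tilde v_3=\varsigma f_m$. Translate $x_*$ to the origin. Approximate $\sqrt m\,e_\theta$ in $L^2\cap L^4$ by a smooth compactly supported field with pure swirl, and apply a smooth radial Fourier cutoff. This gives $\beta$ with $|\beta|^2$ arbitrarily close to $m$ in $L^1\cap L^2$, hence in the Kato norm. \qed

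\subsection{Nested drags}

We now show that amplification factors multiply when drags are placed at well separated scales. Given $\rho>0$, $a_*\ge2$, $q\ge a_*^2$ and an integer $N$, set
\begin{equation}\label{weight}
\rho_k=\rho q^{-k},\qquad \alpha=\frac{\log a_*}{\log q},\qquad W(x)=1+a_*^N\Big(1+\frac{|x|}{\rho_N}\Big)^{-\alpha}.
\end{equation}
We have $W(y)\le2W(x)$ for $|y|\ge|x|/2$, and $|y|W(y)\le|x|W(x)$ for $|y|\le|x|$. Hence, for every function $m$,
\begin{equation}\label{weighted}
\int\frac{|m(y)|W(y)}{|x-y|}\,dy\le4\norm m_{\Kato}W(x).
\end{equation}

\begin{lem}\label{lem:nested}
There are absolute constants $C,C_0$ with the following property. Let $a_*,N\le\Theta$ and $q\ge\Theta^{C_0}$. Let $0\le m_k\le\Theta\langle x\rangle^{-10}$ for $0\le k\le N$, and assume that $a_k=f_{m_k}(0)$ satisfies $|a_k|\le a_*$ for $k<N$. Set $m=\sum_k\rho_k^{-2}m_k(\cdot/\rho_k)$. Then
\begin{equation}\label{nested:inverse}
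|(1+G_m)^{-1}h|\le\Theta^CW\quad\text{whenever }|h|\le W .
\end{equation}
Moreover, for every $x$ there is $k\le N$, equal to $N$ when $x=0$, such that
\begin{equation}\label{nested:profile}
\big|f_m(x)-a_0\cdots a_{k-1}f_{m_k}(x/\rho_k)\big|\le\Theta^Cq^{-1/4}a_*^N .
\end{equation}
\end{lem}

\begin{proof}
Let $G^k$ be the operator associated with the $k$-th term of $m$, and let $T^k=G^k(1+G^k)^{-1}$. Then $T^k1(0)=1-a_k$. Define
\begin{equation*}
\norm\phi_{(k)}=\sup_y\langle y\rangle|\phi(\rho_ky)|+\sup_y|y|^{-1/2}|\phi(\rho_ky)-\phi(0)| .
\end{equation*}
By \eqref{coercive} and the bounds on the kernel of $G$,
\begin{equation}\label{one:level}
\Vert T^kh\Vert_{(k)}\le\Theta^C\norm{\langle y\rangle^{-5}h(\rho_ky)}_{L^2_y}.
\end{equation}

Let $|h|\le W$. Define $\phi_k=T^k(h-\sum_{l<k}\phi_l)$ recursively, and set
\begin{equation*}
c_k=\sum_{l\le k}\phi_l(0),\qquad c_{-1}=0,\qquad \Upsilon=\max_ka_*^{-k}\norm{\phi_k}_{(k)} .
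\end{equation*}
We have $\sum_{l<k}|\phi_l(\rho_ky)-\phi_l(0)|\lesssim\Upsilon q^{-1/2}a_*^k|y|^{1/2}$. Hence \eqref{one:level} gives
\begin{equation}\label{recursion}
\phi_k=T^kh-c_{k-1}T^k1+O(\Theta^Cq^{-1/2}\Upsilon a_*^k),\qquad
c_k=a_kc_{k-1}+T^kh(0)+O(\Theta^Cq^{-1/2}\Upsilon a_*^k),
\end{equation}
where the first error is measured in $\norm\cdot_{(k)}$. Also $\Vert T^kh\Vert_{(k)}\le\Theta^Ca_*^k$, because $W(\rho_ky)\le1+a_*^k|y|^{-\alpha}$. The second relation in \eqref{recursion} yields $|c_k|\le N\Theta^C(1+q^{-1/2}\Upsilon)a_*^k$ for $k<N$. The first one then yields $\Upsilon\le\Theta^C$, provided $C_0$ is large.

Let $f=h-\sum_k\phi_k$. Since $a_*^k\langle x/\rho_k\rangle^{-1}\lesssim W$, we have $|f|\le\Theta^CW$. By construction $\phi_k=G^k(h-\sum_{l\le k}\phi_l)$, so that
\begin{equation*}
(1+G_m)f=h-\sum_{k<l}G^k\phi_l,\qquad |G^k\phi_l|\le\Theta^Ca_*^lq^{k-l}\langle x/\rho_k\rangle^{-1}.
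\end{equation*}
The double sum is at most $\Theta^Cq^{-1}W$, and a Neumann series gives \eqref{nested:inverse}.

When $h=1$, we thus have $|f_m-f|\le\Theta^Cq^{-1}W$. Up to errors of size $\Theta^Cq^{-1/2}a_*^k$, \eqref{recursion} gives $1-c_{k-1}=a_0\cdots a_{k-1}$ and $\phi_k=(1-c_{k-1})T^k1$. Given $x$, choose $k$ such that $\log\rho_k$ is closest to $\log|x|$. We may then replace $\phi_l(x)$ by $\phi_l(0)$ for $l<k$, and by $0$ for $l>k$, with a total error $\Theta^Cq^{-1/4}a_*^N$. This proves \eqref{nested:profile}.
\end{proof}

\section{The inductive statement}\label{sec:induction}

The change of variables $t'=\sigma c^2t$, $x'=\sigma cx$, $(u,E,B)=c(u',E',B')$ reduces \eqref{NSM} to the case $c=\sigma=1$. The new viscosity is $\nu\sigma$, and we still call it $\nu$. From now on we also use the frame that moves along the axis at the speed of light, that is, we replace $x$ by $x+te_3$.

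Write $\F=(E,B)$, $S=(u,\F)$ and $\cA\F=\partial_z\F+(\nabla\times B,-\nabla\times E)$. The system becomes $\cR(S)=0$, where $j=E+P(u\times B)$ and
\begin{equation*}
\cR(S)=\Big(\partial_tu-\partial_zu-\nu\Delta u+P\div(u\otimes u)-P(j\times B),\ \ \partial_t\F-\cA\F+(j,0)\Big).
\end{equation*}
The linearization at $S$ acts on divergence-free $S'=(u',\F')$ by
\begin{gather*}
\cL_SS'=\Big(\partial_tu'-\partial_zu'-\nu\Delta u'+P\div(u\otimes u'+u'\otimes u)-P(j'\times B+j\times B'),\ \ \partial_t\F'-\cA\F'+(j',0)\Big),\\
j'=E'+P(u\times B')+P(u'\times B).
\end{gather*}
On a time interval $[t_1,t_2]\subset[0,1]$ we use the norms
\begin{equation*}
\norm{S'}_X=\norm{S'}_{L^\infty L^2}+\norm{u'}_{L^2H^1},\qquad \norm{(f,h)}_Y=\norm f_{L^2H^{-1}}+\norm h_{L^2L^2}.
\end{equation*}
We say that an operator $\cL$ is \emph{$K$-stable} if $\norm{S'}_X\le K(\norm{S'(t_1)}_2+\norm{\cL S'}_Y)$ for all $S'$.

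All the operators below are lower-order perturbations of the heat and Maxwell operators, so their Cauchy problems are well posed in $X$. Only the size of $K$ is in question. Stability passes to shorter intervals $[t_1,t_2']$. It also survives, with constant $2K$, a perturbation of norm at most $1/(2K)$ from $X$ to $Y$. If we set $[u,B,j]=\norm u_{L^2L^\infty}+\norm B_{L^\infty\cM}+\norm j_{L^2\cM}$, the definition of $\cL_S$ gives
\begin{equation}\label{lipschitz}
\norm{\cL_{S_1}-\cL_{S_2}}_{X\to Y}\lesssim\big(1+[u_1,B_1,j_1]+[u_2,B_2,j_2]\big)\,[u_1-u_2,B_1-B_2,j_1-j_2].
\end{equation}

Let $v_S(t)=u_3(t,0)-1$. A wave sitting at the origin of the moving frame grows at the rate $v_S/2$. We say that an admissible solution $S$ on $[0,T]$, with $T\le1$, belongs to the class $\mathcal C(K,\Gamma)$ if:
\begin{itemize}
\item[(C1)] $\Vert e^{|D|/K}S(t)\Vert_2\le K$ for all $t$;
\item[(C2)] $|v_S(T)|\ge1/K$, and $\int_t^Tv_S\ge-1$ for all $t$;
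\item[(C3)] there is a bounded function $\gamma(t)$ with $\int_0^T|\gamma-v_S|\le\Gamma$ such that $\cL_S+\gamma/2$ is $K$-stable on $[0,T]$.
\end{itemize}
Condition (C3) says that no perturbation grows much faster than a wave at the origin.

\begin{prop}[Adding one generation]\label{prop:step}
There is an integer $A\ge4$ such that, for every $\eta\in(0,1)$, the following holds for all integers $g\ge g_0(\eta,\nu)$. Let $0<\rho\le\exp(-(\log g)^6)$, and let $S\in\mathcal C(g,\frac1{100}|\log\rho|)$ on $[0,T]$, where $T>g^{-A}$. Set
\begin{equation*}
t_0=T-g^{-A},\qquad \varepsilon(t)=\exp\Big(-\frac12\int_t^Tv_S\Big).
\end{equation*}
Then there are $T^\new\in[t_0+\rho^{10},T]$ and a solution $S^\new\in\mathcal C(\rho^{-3},|\log\rho|+\eta g)$ on $[0,T^\new]$ such that:
\begin{enumerate}
\item $\int_0^{T^\new}v_{S^\new}\ge g-2$;
\item $\int_0^{t_0}\norm{u^\new-u}_\infty\le1/g$, and $\Vert e^{\rho^3|D|}(S^\new-S)(t)\Vert_2\le\varepsilon(t)$ for all $t$;
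\item $u^\new(0)=u(0)$, and $\F^\new(0)-\F(0)$ is a Schwartz field with
\begin{equation*}
\norm{(\F^\new-\F)(0)}_{H^s}\le\rho^{\frac12-2s-\eta},\qquad
\norm{\langle x\rangle^n\langle D\rangle^n(\F^\new-\F)(0)}_2\le\rho^{-3n}\varepsilon(0)
\end{equation*}
for $0\le s\le\frac14$ and for all integers $0\le n\le1/\eta$.
\end{enumerate}
\end{prop}

The proof occupies Sections \ref{sec:pulses}, \ref{sec:asymptotics} and \ref{sec:exact}. There, $S=(u,E,B)$ is the given solution and $v=v_S$. We set
\begin{equation*}
M=q=g^A,\qquad N=2\lceil(\log g)^3\rceil,\qquad \rho_k=\rho q^{-k},\qquad Q=\exp\big((\log g)^5\big).
\end{equation*}
We keep track of three kinds of factors.
\begin{itemize}
\item In a factor $g^C$, the exponent does not depend on $A$ or $\eta$. Constants depending on $\eta$ and $\nu$ are absorbed in one factor $g$. The integer $A$ is chosen large compared with all these exponents.
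\item $O(g^{-\infty})$ stands for a quantity that decays faster than every power of $g$, uniformly in $S$ and $\rho$.
\item A factor $Q^C$ is smaller than any fixed negative power of $\rho$ when $g$ is large.
\end{itemize}
By (C1) and the equations, $S$, $j$ and any fixed number of their derivatives in $(t,x)$ are bounded by $g^C$ in $L^2\cap L^\infty$. By (C2), $\varepsilon\le2$. On $[t_0,T]$, which has length $1/M$, both $\varepsilon(t)$ and $v(t)/v(T)$ equal $1+O(g^C/M)$.

\section{A priori estimates for trains of pulses}\label{sec:pulses}

\subsection{The free pulses}

For a Schwartz field $\beta$, write $\beta(s)=e^{is\Delta_h}\beta$. Then
\begin{equation}\label{dispersion}
|\beta(s,x)|\lesssim\langle s\rangle^{-1}\big\langle x_h/\langle s\rangle\big\rangle^{-10}\langle z\rangle^{-10},\qquad
\norm{|\beta(s)|^2}_{\Kato}+\norm{\beta(s)}_3^3\lesssim\langle s\rangle^{-1}.
\end{equation}

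Fix once and for all a profile $\beta$ given by Proposition \ref{prop:amp} with $\varsigma=1$ and $b_0=2$. The function $a(s)=f_{|\beta(s)|^2}(0)$ is locally Lipschitz and tends to $1$ at infinity. Let
\begin{equation*}
a_*=\max_s|a(s)|\ge2,\qquad b_1=\sup_s\norm{f_{|\beta(s)|^2}}_\infty<\infty,
\end{equation*}
and choose $s_0$ such that $|a(s)|\le\frac32$ for $|s|\ge s_0$. We define $\alpha$ and $W$ by \eqref{weight}.

Let $\eta'=\eta/100$ and $\varsigma=\sgn v(T)$. Apply Proposition \ref{prop:amp} again, with the parameters $(\varsigma,b_1,\eta')$. Call the profile $\beta_N$, and set $a'=\varsigma f_{|\beta_N|^2}(0)\ge b_1$. Choose $\theta_N\in(0,1]$, depending on $\eta$, such that
\begin{equation}\label{frozen}
\norm{f_{|\beta_N(\theta_Ns)|^2}-f_{|\beta_N|^2}}_\infty\le\eta'\quad\text{for }|s|\le s_0 .
\end{equation}
For $k<N$ let $\beta_k=\beta$ and $\theta_k=1$.

For $1\le i\le M$, set $t_i=t_0+i/(M(M+1))$ and $\ell_i=(1+i/M)\ell$, where $\ell$ is defined by
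\begin{equation}\label{calibration}
|v(T)|\,a'\sum_{i=1}^M\ell_i\int_{-s_0}^{s_0}a(s)^N\,ds=2g .
\end{equation}
Since $N$ is even and $a$ is Lipschitz on $[-s_0,s_0]$, the integral lies between $a_*^N/(CN)$ and $Ca_*^N$. Define $U=|v(T)|a_*^N$, and define $\Xi$ by $t_{i+1}-t_i=\Xi\ell$. Then
\begin{equation}\label{sizes}
1\le M\ell U\le g^2,\qquad U,\ \Xi\ge\exp\big((\log g)^3\big),\qquad U,\ \Xi,\ \ell^{-1},\ q^N\le Q^{1/10}.
\end{equation}

The pulses are indexed by $p=(i,k)$, with $1\le i\le M$ and $0\le k\le N$. Their carrier frequencies and free envelopes are
\begin{equation*}
\lambda_p=\frac{\ell_i}{2\theta_k\rho_k^2},\qquad
b_p^0(t,x)=\frac{\sqrt\nu}{\rho_k}\,\beta_k\Big(\theta_k\frac{t-t_i}{\ell_i},\frac x{\rho_k}\Big).
\end{equation*}
Thus $\partial_tb_p^0=\frac{i}{2\lambda_p}\Delta_hb_p^0$, and
\begin{equation}\label{carriers}
Q^{-1}\le\rho^2\lambda_p\le Q,\qquad \rho^2|\lambda_p-\lambda_{p'}|\ge Q^{-1}\quad\text{for }p\ne p' .
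\end{equation}
Finally, set
\begin{equation*}
\lambda^*=\max_p\lambda_p,\qquad \Lambda=\Xi^{1/10}\lambda^*,\qquad R=\Xi^{1/10}\rho_N,\qquad J_i=\{|t-t_i|\le2g\ell\},\qquad J=\bigcup_{i=1}^MJ_i .
\end{equation*}
By \eqref{sizes}, there is a smooth function $\omega$ on $[t_0,T]$ with
\begin{equation*}
1\le\omega\le U,\qquad \omega=U\text{ on }J,\qquad \int_{t_0}^T\omega\le g^C,\qquad |\omega'|\le Q^C .
\end{equation*}

\subsection{A smoothing estimate}

On $[t_0,T]$, the velocity $w$ created by the pulses will satisfy
\begin{equation}\label{W}
|w(t,x)|\le
\begin{cases}
g^C&\text{if }t\notin J,\\
g^CU&\text{if }t\in J,\\
O(g^{-\infty})\,U&\text{if }t\in J\text{ and }|x|\ge R .
\end{cases}
\end{equation}
The next lemma is a smoothing estimate in the sense of Kato \cite{Kat}. It gains a factor $1/M$ over the trivial bound, because a wave of moderate frequency cannot be in the ball $|x|<R$ during more than one of the intervals $J_i$. We write
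\begin{equation*}
\F^\natural=(E+e_3\times B,\,B_3)
\end{equation*}
for the components of $\F$ that vanish on plane waves traveling in the direction $e_3$. Note that
\begin{equation}\label{poynting}
|\F^\natural|^2=|\F|^2-2(E\times B)_3,\qquad \big|E\times B-\tfrac12|\F|^2e_3\big|\lesssim|\F||\F^\natural| .
\end{equation}

\begin{lem}\label{lem:smoothing}
Let $\mathcal U(t)f$ be one of
\begin{equation*}
e^{it\Delta_h/(2\lambda_p)}f,\qquad \mathbf 1_{|D|\le\Lambda}e^{t\cA}f,\qquad (e^{t\cA}f)^\natural,
\end{equation*}
where $f$ is divergence free in the last two cases. If $w$ satisfies \eqref{W}, then
\begin{equation*}
\int_{t_0}^T\big\Vert|w|\,\mathcal U(t)f\big\Vert_2^2\,\frac{dt}\omega\le\frac{g^C}M\norm f_2^2 .
\end{equation*}
\end{lem}

\begin{proof}
By \eqref{W} and \eqref{sizes}, it suffices to show that
\begin{equation*}
\int_J\norm{\mathcal U(t)f}^2_{L^2(|x|<R)}dt\lesssim g\ell\norm f_2^2 .
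\end{equation*}

In the third case, \eqref{poynting} shows that the energy of $\F=e^{t\cA}f$ in the half-space $z>z_0$ decreases at the rate $\frac12\int_{z=z_0}|\F^\natural|^2$. Integrating in $t$ and over $|z_0|<R$ gives the bound $2R\norm f_2^2$, and $R\le\ell$.

In the second case we diagonalize $\cA$ and replace $\mathcal U$ by $\chi(D/\Lambda)e^{t(\partial_z\pm i|D|)}$. The formula for radial Fourier transforms bounds the kernel of $\chi(D/\Lambda)^2e^{\pm it|D|}$ by $C\Lambda^2|x|^{-1}(1+\Lambda||x|-|t||)^{-2}$. In the first case, the two-dimensional Schr\"odinger kernel is bounded by $C\lambda_p/|t|$. In both cases, for $|t'|\le2g\ell$, set $\mathcal T_i=\mathbf 1_{|x|<R}\,\mathcal U(t_i+t')$. Schur's test gives, for $i\ne i'$,
\begin{equation*}
\norm{\mathcal T_i\mathcal T_{i'}^*}\lesssim\frac{\Lambda R^2}{|t_i-t_{i'}|}\le g\,\Xi^{-7/10}=O(g^{-\infty}).
\end{equation*}
Hence $\sum_i\norm{\mathcal T_if}_2^2\le2\norm f_2^2$, and we integrate in $t'$.
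\end{proof}

By Duhamel's formula and Minkowski's inequality, the lemma extends to solutions of the corresponding inhomogeneous equations. The norm $\norm f_2$ is then replaced by the sum of the $L^2$ norm of the data and the $L^1L^2$ norm of the source.

\subsection{The paraxial system}

We couple the envelopes to the Stokes flow that they drive:
\begin{equation}\label{paraxial}
\begin{gathered}
\partial_tb_p=\frac i{2\lambda_p}\Delta_hb_p+\frac12w_3b_p,\qquad b_p(0)=b_p^0(0),\\
w=-\cG\big(m(v+w_3)\big),\qquad m=\frac{\varepsilon^2}\nu\sum_p|b_p|^2 .
\end{gathered}
\end{equation}
The second line means that $v+w_3=vf_m$.

\begin{prop}\label{prop:paraxial}
The system \eqref{paraxial} has a smooth axisymmetric solution on $[0,T]$, in which the $b_p$ have pure swirl and $w$ has no swirl. It has the following properties.
\begin{enumerate}
\item On $[0,t_0]$, $\norm w_\infty+\sum_p\norm{b_p}_3=O(g^{-\infty})$.
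\item On $[t_0,T]$, $w$ satisfies \eqref{W} and $\sum_p\norm{b_p}_3\le g^C$.
\item We have
\begin{equation*}
\int_{t_0}^Tw_3(t,0)\,dt\ge\frac32g,\qquad \int_{t_0}^T\Big(\sup_xw_3(t,x)-w_3(t,0)\Big)dt\le\frac12\eta g .
\end{equation*}
\item Let $\mathsf b_p(t,y)=\rho b_p(t,\rho y)$. Then $w(t,\rho y)=\varepsilon^2\cG\mathsf f(t,y)$, and for each fixed $n$,
\begin{equation*}
\norm{\mathsf b_p}_{H^n}+\norm{|y|\mathsf b_p}_2+\norm{(\mathsf f,\partial_t\mathsf f)}_{L^1\cap H^n}\le Q^{C_n}\quad\text{on }[0,T].
\end{equation*}
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{coercive} and elliptic regularity, the map $(b_p)\mapsto(w,\nabla w)$ is Lipschitz on bounded sets from $H^2$ to $L^\infty\times H^2$. So there is a unique solution, with the stated symmetry, as long as its $H^2$ norm stays bounded. We run a continuity argument on
\begin{equation*}
d(t)^2=\sum_p\norm{b_p-b_p^0}^2_{\dot H^{1/2}} .
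\end{equation*}
We use that multiplication by $w$ has norm at most $C(\norm w_\infty+\norm{\nabla w}_3)$ on $\dot H^r$ for $0\le r\le1$, and that $\norm{\nabla w}_3\lesssim\norm m_{3/2}\norm{vf_m}_\infty$.

\emph{Before $t_0$.}
Assume $d^2\le\Xi^{-1/10}$. Since $|t-t_i|\ge\Xi\ell$ for $1\le i\le M$, \eqref{dispersion} and \eqref{embeddings} give $\norm m_{\Kato}+\norm m_{3/2}\le g^C\Xi^{-1/10}$. The same bound follows for $\norm w_\infty+\norm{\nabla w}_3$, and then for each $\Vert b_p-b_p^0\Vert_{\dot H^{1/2}}$. This improves the assumption and proves (1).

\emph{The velocity after $t_0$.}
Assume $d^2\le M^{-1/2}$ on some interval $[t_0,t']$. Then $\norm m_{\Kato}+\norm m_{3/2}\le g^C$. For $t\notin J$, \eqref{dispersion} gives $\norm m_{\Kato}\le\frac12$, so that $\norm w_\infty+\norm{\nabla w}_3\le g^C$.

For $t\in J_i$, let $m^i=\nu^{-1}\sum_k|b^0_{(i,k)}|^2$. By \eqref{dispersion} and \eqref{embeddings},
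\begin{equation*}
\norm{m-m^i}_{\Kato}\le g^CM^{-1/4}.
\end{equation*}
Lemma \ref{lem:nested} applies to $m^i$ with $\Theta=g^C$. By \eqref{weighted}, \eqref{nested:inverse} and a Neumann series,
\begin{equation}\label{perturbed}
|f_m-f_{m^i}|\le g^CM^{-1/4}W,\qquad |w|\le g^C|v(T)|W,\qquad \norm{\nabla w}_3\le g^CU .
\end{equation}
Since $\alpha\log\Xi\gtrsim(\log g)^2/A$, we have $W=O(g^{-\infty})a_*^N$ for $|x|\ge R$. Thus \eqref{W} holds on $[t_0,t']$.

\emph{The envelopes after $t_0$.}
Consider the map $f\mapsto\omega^{-1/2}w_3e^{it\Delta_h/(2\lambda_p)}f$ from $\dot H^r$ to $L^2(t_0,t';\dot H^r)$. Its norm is at most $g^CM^{-1/2}$ for $r=0$, by Lemma \ref{lem:smoothing}, and at most $g^C$ for $r=1$. We interpolate and apply the Cauchy--Schwarz inequality in time. For $0\le r\le\frac34$ and any function $b$, this gives
\begin{equation*}
\norm{w_3b}_{L^1\dot H^r}\le g^CM^{-1/8}\Big(\norm{b(t_0)}_{\dot H^r}+\big\Vert(\partial_t-\tfrac i{2\lambda_p}\Delta_h)b\big\Vert_{L^1\dot H^r}\Big).
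\end{equation*}
Hence the propagator of the linear equation in the first line of \eqref{paraxial} is bounded on $\dot H^r$ by an absolute constant, on all of $[0,t']$. In particular
\begin{equation*}
\norm{b_p-b_p^0}_{\dot H^{1/2}}\lesssim\norm{w_3b_p^0}_{L^1\dot H^{1/2}} .
\end{equation*}

Let $p=(i,k)$. In the last norm, the times outside $J$ contribute at most $g^C/M$, and $J_i$ contributes at most $g^C\ell U\le g^C/M$. On the other intervals $J_{i'}$, \eqref{dispersion} gives $\Vert b_p^0\Vert_{L^2(|x|<R)}\le g^C\Xi^{-9/10}\Vert b_p^0\Vert_2$. There we have
\begin{equation*}
\norm{w_3b_p^0}_2\le O(g^{-\infty})U\rho_k^{1/2},\qquad \norm{w_3b_p^0}_{\dot H^1}\le g^CU\rho_k^{-1/2},
\end{equation*}
so these intervals contribute $O(g^{-\infty})$. Therefore $\Vert b_p-b_p^0\Vert_{\dot H^{1/2}}\le g^C/M$ for each of the $M(N+1)$ pulses. Thus $d^2\le g^C/M$, which improves the assumption. This proves (2) as long as the solution exists.

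\emph{Regularity.}
We work in the variable $y$, where $\mathsf f=-\nu^{-1}(v+w_3)\sum_p|\mathsf b_p|^2$. In this paragraph, bounded means bounded by a power of $Q$. We know that $\mathsf b_p$ is bounded in $H^{3/4}\subset L^4$ and that $w$ is bounded in $L^\infty$. So $\mathsf f$ is bounded in $L^1\cap L^2$ and $\nabla w$ is bounded in $H^1$.

A derivative $\partial^n\mathsf b_p$ solves the same linear equation as $\mathsf b_p$, with the source $\frac12[\partial^n,w_3]\mathsf b_p$. For $n=1$ this source is bounded in $L^2$. It follows that $\mathsf f$ and $\nabla^2w$ are bounded in $L^3$. For $n=2$ the source is at most
\begin{equation*}
C\norm{\nabla^2w}_3\norm{\mathsf b_p}_6+C\norm{\nabla w}_6\norm{\nabla\mathsf b_p}_3\le Q^C\big(1+\norm{\mathsf b_p}_{H^2}\big)^{1/2}.
\end{equation*}
Hence $\mathsf b_p$ is bounded in $H^2$, and the solution exists on $[0,T]$. For $n\ge3$, a bound on the $\mathsf b_p$ in the algebra $H^{n-1}$ gives, by elliptic regularity, a bound on $\nabla w$ in $H^n$, and hence on the source.

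The field $y\mathsf b_p$ solves the same equation with a source of size $Q|\nabla\mathsf b_p|$. Finally, $(1+G_m)\partial_t(vf_m)=v'-G(vf_m\partial_tm)$, and $(1+G_m)^{-1}$ is bounded on $L^\infty$ by \eqref{coercive}. This controls $\partial_t\mathsf f$ and proves (4).

\emph{The gain.}
Let $t\in J_i$ and $s=(t-t_i)/\ell_i$. By \eqref{perturbed} and \eqref{nested:profile}, for each $x$ there is $k$, equal to $N$ at $x=0$, such that
\begin{equation*}
v(t)+w_3(t,x)=|v(T)|\,\varsigma\,a(s)^kf_{|\beta_k(\theta_ks)|^2}(x/\rho_k)+O(g^CM^{-1/4}U).
\end{equation*}
For $|s|\ge s_0$ the main term is $O(g^{-\infty})U$. For $|s|\le s_0$ we use \eqref{frozen}. At $x=0$ the main term is at least $|v(T)|(a'-\eta')a(s)^N$. At every $x$ it is at most
\begin{equation*}
|v(T)|\max\big\{(a'+2\eta')a(s)^N,\ b_1a(s)^N,\ b_1\big\}\le|v(T)|\big((a'+2\eta')a(s)^N+b_1\big).
\end{equation*}
Since $|J|U\le g^C$, the error terms and the times outside $J$ contribute at most $g^CM^{-1/4}$ to the integrals in (3). By \eqref{calibration}, the first integral is at least $2g(1-\eta')-1$, and the second is at most $6\eta'g+1$.
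\end{proof}

\section{Asymptotic analysis of electromagnetic fields}\label{sec:asymptotics}

\subsection{The approximate solution}

Let $\kappa=\frac1{100}$ and $\Sigma=\chi(\rho^{1+\kappa}D)$. Set
\begin{equation*}
\tilde w=(\Sigma-\chi(D))w,\qquad \tilde v=v+\tilde w_3,\qquad B_p=\varepsilon\,(\Sigma b_p)\,e^{i\lambda_pz}.
\end{equation*}
By Proposition \ref{prop:paraxial}(4), applying $\Sigma$ changes $b_p$, $w$ and their products by $O(\rho^{10})$ in all the norms used below. The same statement gives $|\hat w|+|\partial_t\hat w|\le Q^C\varepsilon^2\rho|\xi|^{-2}$. Hence
\begin{equation}\label{w:bounds}
\norm{w-\tilde w}_{L^\infty\cap\dot H^1}+\norm{(\tilde w,\partial_t\tilde w)}_2\le Q^C\varepsilon^2\rho,\qquad \big\Vert\widehat{\tilde w}\big\Vert_1\le Q^C\varepsilon^2 .
\end{equation}
In particular $\tilde w$ satisfies \eqref{W}. We also have
\begin{equation}\label{B:bounds}
\norm{B_p}_{r}\le Q^C\varepsilon\rho^{\frac3r-1}\quad\text{for }\tfrac32\le r\le\infty,\qquad \norm{|x|B_p}_2\le Q^C\varepsilon\rho^{3/2}.
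\end{equation}

For a divergence-free field $H$, let $\cP^\pm H=(\pm i|D|^{-1}\nabla\times H,H)$. Then $\cA\cP^\pm=(\partial_z\mp i|D|)\cP^\pm$. Fields with pure swirl are divergence free, so we may define
\begin{equation}\label{ansatz}
\F_*=(E_*,B_*)=\sqrt2\operatorname{Re}\sum_p\Big(\cP^+B_p+\cP^-\frac{\tilde vB_p}{4i\lambda_p}\Big),\qquad \bar S=S+(\tilde w,\F_*).
\end{equation}
The triple $\bar S=(\bar u,\bar E,\bar B)$ is admissible. We denote its current by $\bar j$.

We measure errors with a Fourier weight. Let $\gamma_*(t)=\sup_x\tilde w_3(t,x)\ge0$ for $t\ge t_0$, and $\gamma_*(t)=0$ for $t<t_0$. Then $\int\gamma_*\le g^C$. Set
\begin{gather*}
\mu=\rho^{-1-2\kappa},\qquad |\xi|_*=\max\{|\xi|,20\lambda^*\},\qquad \mathsf a(\xi)=\min\{1,|\xi|_*/\Lambda\},\\
Z(t,\xi)=\langle\xi_h/\mu\rangle\exp\Big(\frac{|\xi|_*}\Lambda+\frac12\mathsf a(\xi)\int_t^T\gamma_*\Big).
\end{gather*}
We also write $Z$ for the operator $Z(t,D)$. The decrease of $Z$ in time will absorb the growth of the frequencies above $\Lambda$. The weight has the following properties.
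\begin{itemize}
\item Its exponential factor is submultiplicative in $\xi$, and $|\nabla_\xi\log Z|\lesssim1/\mu$.
\item The exponent is constant on $|\xi|\le20\lambda^*$, and it has Lipschitz constant $g^C/\Lambda\le1/\lambda^*$.
\item $Z\lesssim1$ on the set $\mathcal O=\{|\xi_h|\le\mu,\ |\xi|\le20\lambda^*\}$.
\end{itemize}
By (C1), the parts of $S$ and $j$ with frequencies $|\xi|\ge\rho^{-1}$ are $O(\rho^{10})$ in $Z$-weighted Sobolev norms of any fixed order. We discard them without comment in products with $\tilde w$ or $\F_*$.

\begin{lem}\label{lem:residual}
On $[0,T]$ we have
\begin{equation*}
\norm{Z(\bar j-j-\tilde v\,e_3\times B_*)}_2\le\rho^{9/10}\varepsilon,\qquad \norm{\varepsilon^{-1}Z\cR(\bar S)}_Y\le\rho^{9/10}.
\end{equation*}
\end{lem}

\begin{proof}
All terms have their Fourier support in $\mathcal O$, so we may omit $Z$. We write $\simeq$ for equality up to $Q^C\rho\varepsilon$ in $L^2$. On the Fourier supports of $B_p$, $\tilde vB_p$ and $\tilde w\times B_p$, we have $|\xi-\lambda_pe_3|\lesssim\rho^{-1-\kappa}$. By \eqref{carriers}, on these supports,
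\begin{equation*}
\Big|\frac\xi{|\xi|}-e_3\Big|+\Big||\xi|-\xi_3-\frac{|\xi_h|^2}{2\lambda_p}\Big|+\Big|\frac{|\xi|+\xi_3}{2\lambda_p}-1\Big|\le\rho^{9/10}.
\end{equation*}
These three fields have $L^2$ norm at most $Q^C\rho^{1/2}\varepsilon$. So, up to $\simeq$, the operator $P$ acts on them as the horizontal projection, and $\cP^\pm H\simeq(\pm H\times e_3,H)$ for $H=B_p$ or $H=\tilde vB_p$.

\emph{Ohm's law.}
By axisymmetry, $u(t,0)=(1+v)e_3$. By \eqref{B:bounds} and \eqref{w:bounds}, $(u-u(t,0))\times B_*\simeq0$ and $\tilde w\times B\simeq0$. Since $B_*$ is horizontal,
\begin{equation*}
\bar j-j\simeq B_*\times e_3+(1+v+\tilde w_3)\,e_3\times B_*=\tilde v\,e_3\times B_* .
\end{equation*}

\emph{Maxwell's equations.}
By \eqref{paraxial}, \eqref{w:bounds} and $\varepsilon'=v\varepsilon/2$,
\begin{equation*}
(\partial_t-\cA)\cP^+B_p\simeq\frac12\cP^+(\tilde vB_p),\qquad
(\partial_t-\cA)\cP^-\frac{\tilde vB_p}{4i\lambda_p}\simeq-\frac12\cP^-(\tilde vB_p).
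\end{equation*}
Summing, we get $(\partial_t-\cA)\F_*\simeq(\tilde vB_*\times e_3,0)\simeq-(\bar j-j,0)$.

\emph{The momentum equation.}
We estimate in $H^{-1}$ and neglect terms of size $Q^C\rho\varepsilon$. By \eqref{w:bounds}, this disposes of $(\partial_t-\partial_z)\tilde w$ and of the new convective terms. The error in Ohm's law, multiplied by $\bar B$, is negligible because $\Vert\bar B\Vert_3\le Q^C$. The products $j\times B_*$ and $(\tilde ve_3\times B_*)\times B$ are negligible because their frequencies exceed $\rho^{-2}/(2Q)$.

There remains
\begin{equation*}
(\tilde v\,e_3\times B_*)\times B_*=-\tilde v|B_*|^2e_3 .
\end{equation*}
In $|B_*|^2$, the terms that involve the second summand of \eqref{ansatz} carry a factor $\lambda_p^{-1}$ and are negligible. By \eqref{carriers}, the terms $B_p\cdot B_{p'}$, their conjugates, and the terms $B_p\cdot\overline{B_{p'}}$ with $p\ne p'$ have frequencies above $\rho^{-2}/(2Q)$. Their $L^2$ norms are at most $Q^C\rho^{-1/2}\varepsilon$, so they are negligible too. We are left with $-\tilde v\sum_p|B_p|^2e_3$, which we may replace by $-\nu m(v+w_3)e_3$. By \eqref{paraxial}, the projection of this force is $-\nu\Delta w$. By \eqref{w:bounds}, it agrees with $-\nu\Delta\tilde w$ up to a negligible term.
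\end{proof}

\subsection{Stability of the approximate solution}

\begin{prop}\label{prop:stability}
The operator $\cL_{\bar S}+\gamma/2$ is $2g$-stable on $[0,t_0]$. The operators $\cL_{\bar S}+\gamma_*/2$ and $\cL_{\bar S}+\gamma_*\mathsf a(D)/2$ are $Q^C$-stable on $[t_0,T]$.
\end{prop}

\begin{proof}
Lemma \ref{lem:residual} and \eqref{embeddings} bound the $\cM$ norm of the error in Ohm's law by $C\mu^{1/2}\rho^{9/10}$. Together with \eqref{w:bounds} and \eqref{B:bounds}, this gives
\begin{equation}\label{small:1}
\norm{\tilde w}_3+\norm{B_*}_{3/2}+\norm{\bar j-j-\tilde v\,e_3\times B_*}_{\cM}\le\rho^{1/4}.
\end{equation}
On $[0,t_0]$, Proposition \ref{prop:paraxial}(1) and \eqref{small:1} show that $[\tilde w,B_*,\bar j-j]=O(g^{-\infty})$. The first assertion follows from (C3) and \eqref{lipschitz}.

We now work on $[t_0,T]$, where $\norm{B_*}_{\cM}\le g^C$. Let $\cL$ be either of the last two operators. In both cases $\gamma_*/2$ is multiplied by a symbol with values in $[0,1]$ which equals $1$ for $|\xi|\ge\Lambda$, and this is all we use. Set
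\begin{equation*}
\mathcal D=\norm{S'(t_0)}_2+\norm{\cL S'}_Y,\qquad \mathcal E_0=\big(\rho^{1/4}\norm{S'}_X+\mathcal D\big)\big(\norm{S'}_X+\mathcal D\big).
\end{equation*}
We call a function of time a \emph{remainder}, and denote it by $\mathcal E$, if its $L^1$ norm is at most $Q^C\mathcal E_0$. In the energy estimates below, the terms coming from $\cL S'$ are remainders.

Split $u'=u^\flat+u^\sharp$ into frequencies below and above $\rho^{-1/2}$. Split $\F'=\F'_<+\F'_>$ into frequencies below and above $\Lambda$. By Bernstein's inequality and \eqref{B:bounds},
\begin{equation}\label{small:2}
\Vert u^\sharp\Vert_2\le\rho^{1/2}\norm{\nabla u'}_2,\qquad \big\Vert|u^\flat||B_*|\big\Vert_2\le Q^C\rho^{1/4}\norm{\nabla u'}_2 .
\end{equation}
The linearized current is
\begin{equation*}
j'=E'+P(u\times B')+P(u'\times B)+P(\tilde w\times B')+P(u'\times B_*).
\end{equation*}
It satisfies $\norm{j'}_{L^2L^2}\le Q^C\norm{S'}_X$. By \eqref{small:1}, its last two terms are at most $C\rho^{1/4}\norm{S'}_X$ in $L^2L^{6/5}$. Define
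\begin{equation*}
\mathsf X=\Vert(u^\flat,\F')\Vert_{L^\infty L^2},\qquad \mathsf Y^2=\int_{t_0}^T\Vert\nabla u^\sharp\Vert_2^2\,\frac{dt}\omega,\qquad
\mathsf N(t)=\big\Vert|\tilde w|\F'_<\big\Vert_2+\big\Vert|\tilde w|(\F')^\natural\big\Vert_2 .
\end{equation*}

\emph{Low frequencies of the velocity.}
Test the momentum equation with $u^\flat$. By \eqref{small:1} and \eqref{small:2}, every term containing $\tilde w$, $B_*$, $\bar j-j$ or $u^\sharp$ is a remainder. The other terms have coefficients bounded by $g^C$. Hence
\begin{equation}\label{energy:1}
\frac d{dt}\Vert u^\flat\Vert_2^2+\nu\Vert\nabla u^\flat\Vert_2^2\le g^C\mathsf X^2+\mathcal E .
\end{equation}

\emph{High frequencies of the velocity.}
Test with $u^\sharp$. By \eqref{small:1} and \eqref{small:2}, the convective terms and the terms $j'\times B$ and $j\times B'$ give remainders. Up to another remainder, we are left with
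\begin{equation*}
-\langle j',u^\sharp\times B_*\rangle+\big\langle(\tilde v\,e_3\times B_*)\times B',u^\sharp\big\rangle .
\end{equation*}
In $j'$, the part $P(u^\sharp\times B_*)$ has a nonpositive contribution. The parts $P(u^\flat\times B_*)$ and $P(u'\times B)$ give remainders, the latter by the duality between $L^6$ and $L^{6/5}$.

The terms containing both $\tilde w$ and $B'_>$ involve only the frequencies of $u'$ above $\Lambda/2$. They are remainders, because $\norm{\tilde w}_\infty\norm{B_*}_\infty/\Lambda\le Q^C\rho$. All the other terms are at most $g^C(\mathsf X+\mathsf N)\Vert\nabla u^\sharp\Vert_2$. Hence
\begin{equation}\label{energy:2}
\frac d{dt}\Vert u^\sharp\Vert_2^2+\nu\Vert\nabla u^\sharp\Vert_2^2\le g^C(\mathsf X^2+\mathsf N^2)+\mathcal E .
\end{equation}

\emph{The electromagnetic field.}
By \eqref{poynting},
\begin{equation*}
-2\langle\tilde w\times B',E'\rangle=2\int\tilde w\cdot(E'\times B')\le\int\tilde w_3|\F'|^2+C\mathsf N\mathsf X\le\gamma_*\norm{\F'_>}_2^2+C\mathsf N\mathsf X .
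\end{equation*}
The first term on the right is absorbed by the damping in $\cL$. Hence
\begin{equation}\label{energy:3}
\frac d{dt}\norm{\F'}_2^2\le g^C\mathsf X\big(\mathsf X+\mathsf N+\Vert\nabla u^\sharp\Vert_2\big)+\mathcal E .
\end{equation}

\emph{Conclusion.}
We have $\int\norm{\tilde w}_\infty\le g^C$ and $\int\Vert\nabla u^\sharp\Vert_2\le g^C\mathsf Y$. The equation for $\F'$ therefore gives
\begin{equation*}
\norm{(\partial_t-\cA)\F'}_{L^1L^2}\le g^C(\mathsf X+\mathsf Y)+Q^C\mathcal E_0^{1/2}.
\end{equation*}
By Lemma \ref{lem:smoothing},
\begin{equation}\label{energy:4}
\int_{t_0}^T\mathsf N^2\,\frac{dt}\omega\le\frac{g^C}M(\mathsf X^2+\mathsf Y^2)+Q^C\mathcal E_0 .
\end{equation}
Divide \eqref{energy:2} by $\omega$ and integrate. The term containing $\omega'$ is a remainder by \eqref{small:2}, and $T-t_0=1/M$. So $\mathsf Y^2$ also obeys a bound of the form \eqref{energy:4}.

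Next integrate \eqref{energy:1} and \eqref{energy:3}, using the Cauchy--Schwarz inequality and $\int\omega\le g^C$. This gives the same bound for $\mathsf X^2$. Since $M=g^A$ with $A$ large, we conclude that $\mathsf X^2+\mathsf Y^2\le Q^C\mathcal E_0$.

Finally, \eqref{energy:1}, \eqref{energy:2} and \eqref{energy:4} give $\norm{S'}_X^2\le Q^C\mathcal E_0$. As $Q^C\rho^{1/4}$ is small, this implies $\norm{S'}_X\le Q^C\mathcal D$.
\end{proof}

\section{Closing the estimates and proof of Theorem \ref{thm:main}}\label{sec:closing}

\subsection{Proof of Proposition \ref{prop:step}}\label{sec:exact}

\emph{The weighted linear estimate.}
We claim that
\begin{equation}\label{conjugation}
\big\Vert Z\cL_{\bar S}Z^{-1}-\cL_{\bar S}-\tfrac12\gamma_*\mathsf a(D)\big\Vert_{X\to Y}\le\rho^{\kappa/3}.
\end{equation}
The term $\frac12\gamma_*\mathsf a(D)$ comes from the time derivative. The rest comes from the operators $ZbZ^{-1}-b$, where $b$ is a coefficient of $\cL_{\bar S}$. In Fourier variables, such an operator has the kernel $\hat b(\xi-\xi')(Z(\xi)/Z(\xi')-1)$, up to a constant. If $b$ is one of $u,B,j,\tilde w$, its norm on $L^2$ is at most $Q^C\rho^\kappa$, because $|\nabla\log Z|\lesssim1/\mu$.

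Now let $b$ be $B_*$ or $\bar j-j$. These coefficients act only from $H^1$ to $L^2$ or from $L^2$ to $H^{-1}$. We have $\norm b_2\le Q^C\rho^{1/2}$, and $\hat b$ is supported in $\{|\xi_h|\lesssim\rho^{-1-\kappa},\ |\xi|\le4\lambda^*\}$. We split the kernel in two parts.
\begin{itemize}
\item Where $|\xi|,|\xi'|\le20\lambda^*$, we have $|Z(\xi)/Z(\xi')-1|\lesssim\rho^\kappa$. By the last inequality in \eqref{embeddings}, this part has norm at most $C\rho^\kappa\Vert|\xi_h|^{1/2}\hat b\Vert_2\le Q^C\rho^{\kappa/2}$.
\item Elsewhere, both frequencies exceed $10\lambda^*$ and $Z(\xi)/Z(\xi')\lesssim1$. This part has norm at most $C\Vert\hat b\Vert_1/\lambda^*\le Q^C\rho^{1/2-\kappa}$.
\end{itemize}
This proves \eqref{conjugation}.

We combine \eqref{conjugation} with Proposition \ref{prop:stability}, on the intervals $[0,t_0]$ and $[t_0,T]$. Dividing by $\varepsilon$ adds $v/2$ to the operator. On the first interval, replacing $\gamma$ by $v$ costs at most the factor $\exp\int|\gamma-v|\le\rho^{-1/100}$. On the second, $\varepsilon$ is comparable to $1$. Therefore, on $[0,T]$,
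\begin{equation}\label{linear}
\norm{\varepsilon^{-1}ZS'}_X\le\rho^{-1/50}\Big(\norm{(\varepsilon^{-1}ZS')(0)}_2+\norm{\varepsilon^{-1}Z\cL_{\bar S}S'}_Y\Big).
\end{equation}

\emph{The exact solution.}
We have $\int|\xi|^{-2}\langle\xi_h/\mu\rangle^{-2}d\xi\lesssim\mu$. With \eqref{embeddings}, this gives
\begin{equation}\label{bernstein}
\Vert\hat f\Vert_1\lesssim\mu^{1/2}\norm{\langle D_h/\mu\rangle\nabla f}_2,\qquad \norm f_{\cM}\lesssim\mu^{1/2}\norm{\langle D_h/\mu\rangle f}_2 .
\end{equation}
In a product, the factor $\langle\xi_h/\mu\rangle$ of $Z$ can be placed on one of the two functions, and the exponential factor is submultiplicative. Applying \eqref{bernstein} to the absolute values of the Fourier transforms, we obtain
\begin{equation}\label{products}
\norm{Z(f_1f_2)}_2\lesssim\mu^{1/2}\norm{Z\nabla f_1}_2\norm{Zf_2}_2,\qquad
\norm{Z(f_1f_2)}_{H^{-1}}\lesssim\mu^{1/2}\norm{Zf_1}_2\norm{Zf_2}_2 .
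\end{equation}

The equation $\cR(\bar S+S')=0$ reads
\begin{equation*}
\cL_{\bar S}S'=-\cR(\bar S)-\Big(P\div(u'\otimes u')-P\big(j'\times B'+j''\times(\bar B+B')\big),\ (j'',0)\Big),
\end{equation*}
where $j''=P(u'\times B')$. We prescribe $S'(0)$ so that
\begin{equation}\label{data}
\bar S(0)+S'(0)=S(0)+\Big(0,\ \sqrt2\,\varepsilon(0)\operatorname{Re}\sum_p\cP^+\big(b_p^0(0)e^{i\lambda_pz}\big)\Big).
\end{equation}
Since $\Sigma b_p^0=b_p^0$, this only removes $\tilde w(0)$ and the $\cP^-$ terms of \eqref{ansatz}. Thus $\norm{ZS'(0)}_2\le\rho^{9/10}\varepsilon(0)$.

Consider the ball $\norm{\varepsilon^{-1}ZS'}_X\le\rho^{4/5}$. We use \eqref{products}, the bounds on $ZbZ^{-1}$ obtained above, and $\varepsilon\le2$. They show that the nonlinear terms, measured in the weighted norm of \eqref{linear}, have Lipschitz constant at most $Q^C\mu^{1/2}\rho^{4/5}\le\rho^{1/4}$ on this ball. By \eqref{linear} and Lemma \ref{lem:residual}, the contraction principle gives a solution $S'$ in the ball. The iteration preserves admissibility. Set $S^\new=\bar S+S'$. By \eqref{bernstein} and \eqref{products},
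\begin{equation}\label{remainder}
[u',B',j^\new-\bar j]\le\rho^{1/4}.
\end{equation}

\emph{Properties of the new solution.}
Assertion (2) of Proposition \ref{prop:step} follows from Proposition \ref{prop:paraxial}(1), \eqref{w:bounds}, \eqref{B:bounds}, \eqref{remainder} and the bound on $ZS'$, since $\Lambda\le\rho^{-3}$. It implies (C1) with $K=\rho^{-3}$. Assertion (3) is read off from \eqref{data}, \eqref{sizes} and \eqref{carriers}.

By Proposition \ref{prop:paraxial}(3) and \eqref{remainder}, $\int_{t_0}^T(v_{S^\new}-1)>g$. Let $T^\new$ be the first time at which $\int_{t_0}^t(v_{S^\new}-1)=g$. Then $v_{S^\new}(T^\new)\ge1$, and $\int_t^{T^\new}v_{S^\new}\ge0$ for $t_0\le t\le T^\new$. For $t\le t_0$, (C2) and assertion (2) give $\int_t^{t_0}v_{S^\new}\ge-2$. This proves (C2) for $S^\new$, as well as assertion (1). By (C1), $\norm{u^\new}_\infty\le\rho^{-8}$, so $T^\new\ge t_0+\rho^{10}$.

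Let $\gamma^\new=\gamma$ on $[0,t_0)$ and $\gamma^\new=\gamma_*$ on $[t_0,T]$. By Proposition \ref{prop:stability}, \eqref{lipschitz} and \eqref{remainder}, the operator $\cL_{S^\new}+\gamma^\new/2$ is $Q^C$-stable. By Proposition \ref{prop:paraxial}(3),
\begin{equation*}
\int_0^T|\gamma^\new-v_{S^\new}|\le\frac1{100}|\log\rho|+\frac12\eta g+1 .
\end{equation*}
This proves (C3) and completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:main}}

We work in the normalization of Section \ref{sec:induction}. By density, we may assume that $(\bar u_0,\bar E_0,\bar B_0)$ has a smooth, compactly supported Fourier transform and that $\bar u_0(0)\ne e_3$. A vanishing velocity does not need to be changed.

Picard iteration in the algebra with norm $\Vert\langle D\rangle^2e^{|D|}\cdot\Vert_2$ gives an admissible solution $S^0$ with these data on some interval $[0,T_0]$. We take $T_0$ as small as the theorem requires, and so small that $v_{S^0}(T_0)\ne0$ and $\int_0^{T_0}|v_{S^0}|\le1$. By Gr\"onwall's lemma, $S^0\in\mathcal C(K,0)$ for some $K$.

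\emph{Choice of parameters.}
Let $\eta_1=\frac14-s$. For a large integer $g_1\ge K$, define $g_{n+1}=\lceil\exp(g_n^{1/20})\rceil$. Choose $\eta_n$ nonincreasing and tending to $0$ so slowly that $g_n\ge g_0(\eta_n,\nu)$ and $\eta_n\ge g_n^{-1/4}$. Set
\begin{equation*}
\rho_1=\exp\big(-(\log g_1)^6\big),\qquad \rho_{n+1}=\exp(-200\eta_ng_n).
\end{equation*}
Then $|\log\rho_n|\le200(\log g_n)^{20}$ for all $n$. If $g_1$ is large, it follows that
\begin{equation*}
\rho_n^{-3}\le g_{n+1},\qquad |\log\rho_n|+\eta_ng_n\le\tfrac1{100}|\log\rho_{n+1}|,\qquad \rho_{n+1}\le\exp\big(-(\log g_{n+1})^6\big),
\end{equation*}
and in particular $g_{n+1}^{-A}<\rho_n^{10}$.

We may therefore apply Proposition \ref{prop:step} repeatedly, with the parameters $(\eta_n,g_n,\rho_n)$. It produces a solution $S^n$ on $[0,T_n]$ from $S^{n-1}$. The times $\tau_n=T_{n-1}-g_n^{-A}$ increase and the times $T_n$ do not increase. Both sequences converge to the same limit $T_*\in(0,T_0]$.

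\emph{Convergence.}
Fix $n_0$. By assertion (2), $\int_0^{\tau_{n_0}}|v_{S^n}|$ is bounded independently of $n\ge n_0$. By assertion (1), the function $\varepsilon$ used at step $n+1$ therefore satisfies $\varepsilon\le C(n_0)e^{-g_n/2}$ on $[0,\tau_{n_0}]$. For every $k$, assertion (2) now gives
\begin{equation*}
\sup_{t\le\tau_{n_0}}\norm{S^{n+1}(t)-S^n(t)}_{H^k}\le C(n_0,k)\exp\big(600k\eta_ng_n-\tfrac12g_n\big).
\end{equation*}
The right-hand side is summable, because $\eta_n\to0$. Hence $S^n$ converges to an admissible solution $S^\infty\in C([0,T_*);H^k)$, for every $k$. By the equations, it is smooth in time.

In the same way, assertion (3) shows that the initial data converge in the Schwartz space. The initial velocity is never changed. The total change of the data in $H^s$ is at most $\sum_n\rho_n^{\eta_1}$, which is arbitrarily small when $g_1$ is large.

\emph{Blow-up.}
The interval $[\tau_{n+1},T_n]$ has length $g_{n+1}^{-A}$, and $|v_{S^n}|\le g_{n+1}^C$. By assertions (1) and (2),
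\begin{equation*}
\int_0^{\tau_{n+1}}v_{S^\infty}\ge\int_0^{T_n}v_{S^n}-1-\sum_{l>n}\frac1{g_l}\ge g_n-4 .
\end{equation*}
In the original variables, this is \eqref{blowup}. \qed

\end{document}
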